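\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\LB}{\underline{\mathcal L}}
\newcommand{\mm}{\mathfrak m}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\begin{document}

\title[Artin approximation for formal CR mappings]{Artin approximation for formal CR mappings and convergence of the reflection mapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\subset\C^n$ be a real-analytic generic submanifold, minimal at the origin. Merker proved that the reflection mapping of a CR-transversal formal map from $M$ into a generic real-analytic submanifold converges, and deduced that such a map can be approximated by holomorphic ones. We remove the hypotheses on the map and on the target. Every formal map from $M$ into a real-analytic set $M'$ has the form $H(t,\sigma(t))$, where $\sigma$ is formal and $H$ is a holomorphic map sending $M\times\C^r$ into $M'$. Thus Artin's approximation theorem holds for all formal CR mappings with minimal source. For generic targets, the reflection mapping converges modulo an explicit ideal, which is zero in the CR-transversal case. The same results hold for $1$-nonminimal sources. Finally, we determine which sources have the approximation property, among real hypersurfaces and among submanifolds whose CR orbits have constant dimension. A hypersurface has it if and only if it is minimal, $1$-nonminimal or Levi-flat.
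\end{abstract}

\maketitle

\begin{center}\small
\textbf{Table of contents}\par\smallskip
\begin{tabular}{l}
1. Introduction\\
2. Preliminaries: formal series and their specializations\\
3. Local geometry of the pair of foliations\\
4. Separation of variables along Segre chains\\
5. Separation of variables for $1$-nonminimal sources\\
6. Existence of holomorphic maps and convergence of the reflection mapping\\
7. Formal CR mappings that cannot be approximated
\end{tabular}
\end{center}

\section*{\S1. Introduction}

\subsection*{1.1. Formal CR mappings}
All objects are germs at the origin. Let $M\subset\C^n$ be a real-analytic generic submanifold of codimension $d\ge1$ and CR dimension $m=n-d\ge1$, and let $\M\subset\C^n_t\times\C^n_\tau$ be its complexification. Let $M'=\{\rho'(t',\bar t')=0\}\subset\C^{n'}$ be a real-analytic set, possibly singular. A \emph{formal CR mapping} $h\colon M\to M'$ is an element $h\in\C[[t]]^{n'}$, with $h(0)=0$, such that
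\[
\rho'\big(h(t),\bar h(\tau)\big)=0\quad\text{on }\M. \tag{1.2}
\]
By Artin's theorem over $\R$, this condition does not depend on the choice of the equations $\rho'$.

We say that $M$ has the \emph{approximation property} if, for all such $M'$ and $h$ and every integer $N$, some holomorphic map sending $M$ into $M'$ agrees with $h$ up to order $N$. Artin's theorem applied to (1.2) does not give this property, because the solutions it produces depend on both $t$ and $\tau$.

\subsection*{1.3. Earlier results}
Suppose for the moment that $M'$ is generic, of CR dimension $m'$. Choose coordinates $t'=(z',w')$ and $\tau'=(\zeta',\xi')$, with $z',\zeta'\in\C^{m'}$, in which its complexification is a graph $\xi'=\Theta'(\zeta',t')$. Split $h=(f,g)$ accordingly. The \emph{reflection mapping} of $h$ is
\[
\mathcal R'_h(\tau',t)=\xi'-\Theta'(\zeta',h(t)). \tag{1.4}
\]
The map $h$ is \emph{CR-transversal} if there is no nonzero $F\in\C[[z']]$ such that $F\circ f$ vanishes on the Segre variety $S_0=\{t:(t,0)\in\M\}$.

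The main theorem of Merker \cite[Th\'eor\`eme 1.23]{Me2} states that $\mathcal R'_h$ converges if $M$ is minimal and $h$ is CR-transversal. Such a map can then be approximated \cite[Corollaire 7.147]{Me2}. Results of this kind were obtained under stronger conditions on $h$ by Mir \cite{Mi1} and by Baouendi, Mir and Rothschild \cite{BMR}. Suny\'e \cite{Su} later treated maps with nonvanishing Jacobian between hypersurfaces, the source being minimal.

For arbitrary maps, approximation has been proved under algebraicity assumptions on the target. Meylan, Mir and Zaitsev \cite{MMZ} established it for $M$ minimal and $M'$ real-algebraic. Mir \cite{Mi3} extended it to partially algebraic targets, and to sources whose CR orbits have constant codimension at most one. For real-analytic targets and minimal sources, Lamel and Mir \cite{LM1} proved that a divergent map sends $M$ into the set of points of infinite D'Angelo type. Their theorem settles the convergence problem, but it does not produce holomorphic maps when $h$ diverges. The question of a CR version of Artin's theorem was raised in \cite[\S15]{Me1}; see also the surveys \cite{Mi2,LM2}. To our knowledge it has remained open for minimal sources and real-analytic targets.

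It was conjectured in \cite{Me2} that minimality at a Zariski-generic point would suffice for the convergence of $\mathcal R'_h$. Kossovskiy and Shafikov \cite{KS} found hypersurfaces in $\C^2$ for which this fails. On the other hand, formal equivalences converge for $1$-nonminimal hypersurfaces in $\C^2$ (Juhlin and Lamel \cite{JL}), and more generally for those of Fuchsian type \cite{EKL}.

\subsection*{1.5. CR orbits of codimension one}
Let $O\subset M$ be the local CR orbit of $0$, and let $\delta$ be its codimension in $M$. Thus $M$ is minimal if and only if $\delta=0$. One has $O=M\cap W$ for a complex submanifold $W\subset\C^n$ of codimension $\delta$. When $\delta=1$, an \emph{equation of $W$} is a holomorphic function $w$ with $W=\{w=0\}$ and $dw(0)\ne0$. In that case we say that $M$ is
\begin{itemize}
\item \emph{$1$-nonminimal} if there is no equation $w$ of $W$ such that $\operatorname{Im}w|_M$ vanishes to second order along $O$;
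\item \emph{flat} if some equation of $W$ is real on $M$;
\item \emph{irregular} in the remaining case.
\end{itemize}
A hypersurface always has $\delta\le1$, and it is flat exactly when it is Levi-flat. A nonminimal hypersurface which is not Levi-flat has an equation $\operatorname{Im}w=(\operatorname{Re}w)^\mu\phi(z,\bar z,\operatorname{Re}w)$ in normal coordinates, with $\phi(z,\bar z,0)\not\equiv0$. It is irregular if $\mu\ge2$. It is $1$-nonminimal if $\mu=1$, because $\arctan\phi(z,\bar z,0)$ is not pluriharmonic. Our terminology therefore extends the usual one.

\subsection*{1.6. Main result}
If $M'$ contains a family of complex varieties, one obtains divergent maps by substituting formal series for the parameters along these varieties. Our main theorem says that every divergent map arises in this way.

\begin{stmt}{Theorem 1.7}
Let $M$ be minimal or $1$-nonminimal, let $M'\subset\C^{n'}$ be any real-analytic set, and let $h\colon M\to M'$ be any formal CR mapping. For every $N\ge1$ there exist an integer $r$, a holomorphic germ $H\colon(\C^n\times\C^r,0)\to(\C^{n'},0)$ and $\sigma\in\C[[t]]^r$, vanishing to order at least $N$, such that
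\[
H(M\times\C^r)\subset M'\qquad\text{and}\qquad h(t)=H(t,\sigma(t)).
\]
In particular $M$ has the approximation property.
\end{stmt}

\subsection*{1.8. The reflection mapping}
The series (1.4) does not always converge. If $M'$ is the quadric $\operatorname{Im}w'=\operatorname{Re}(z_1'\bar z_2')$ and $h=(\varpi(t),0,0)$ with $\varpi$ divergent, then $\mathcal R_h'=\xi'+i\varpi(t)\zeta_2'$. The divergence occurs in a direction which $\bar f$ does not reach. This leads us to the ideal
\[
\mathcal I_h=\{F\in\C\{t,\zeta'\}:\ F(t,\bar f(\tau))=0\text{ on }\M\}.
\]

\begin{stmt}{Theorem 1.9}
Let $M$ be minimal or $1$-nonminimal, let $M'$ be generic, and let $h\colon M\to M'$ be any formal CR mapping. Then each component of $\mathcal R_h'$ is congruent to a convergent series modulo $\mathcal I_h\cdot\C[[t,\tau']]$. One has $\mathcal I_h=0$, so that $\mathcal R_h'$ converges, in each of the following cases:
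\begin{itemize}
\item[(i)] $h$ is CR-transversal;
\item[(ii)] the generic rank of $h$ is at least $m'+d$.
\end{itemize}
\end{stmt}

For minimal $M$, case (i) is Merker's theorem, and case (ii) extends Suny\'e's theorem on the reflection mapping to all codimensions.

\subsection*{1.10. Optimality}
The hypothesis on the source is sharp in the following sense.

\begin{stmt}{Theorem 1.11}
Suppose that $\delta\le1$, or that the CR orbits of $M$ have constant dimension.
\begin{itemize}
\item[(1)] $M$ has the approximation property if and only if it is minimal, $1$-nonminimal or flat.
\item[(2)] The reflection mappings of all CR-transversal formal maps from $M$ into generic real-analytic submanifolds converge if and only if $M$ is minimal or $1$-nonminimal.
\end{itemize}
\end{stmt}

This covers every real hypersurface. We do not decide the remaining case, where $\delta\ge2$ and the dimension of the orbits varies.

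\subsection*{1.12. Applications}
Let $\mathcal E'$ be the set of points of $M'$ that lie on a complex curve contained in $M'$.

\begin{stmt}{Corollary 1.13}
Let $M$ be minimal or $1$-nonminimal.
\begin{itemize}
\item[(1)] If $h\colon M\to M'$ diverges, then (1.2) holds for every real-analytic germ $\rho'$ vanishing on $\mathcal E'$. If $M'$ contains no complex curve, then $h$ converges.
\item[(2)] Every formal equivalence from $M$ onto a holomorphically nondegenerate generic submanifold converges.
\item[(3)] A generic real-analytic submanifold formally equivalent to $M$ is biholomorphically equivalent to $M$. This also holds when $M$ is flat.
\end{itemize}
\end{stmt}

For minimal $M$, part (1) is the theorem of \cite{LM1}, and parts (2) and (3) are in \cite{Me2,BMR}. For $1$-nonminimal hypersurfaces in $\C^2$, parts (2) and (3) are in \cite{JL}.

\subsection*{1.14. Method}
As in \cite{BER2,Mi1,BMR,Me2,Su,LM1}, we argue by induction along Segre chains and use Artin's theorem at each step. Those works propagate the convergence of certain series. We propagate a different assertion: in any analytic relation between a series in $t$ and a series in $\tau$, one of the two may be replaced by any other solution of the convergent equations that it satisfies (Theorem 4.2). For algebraic targets, a comparable role is played in \cite{MMZ} by the Zariski closure of the graph of $h$. The finiteness properties used there are replaced here by the elementary Lemma 2.6. The $1$-nonminimal case also requires a result on series in one variable and their dilations (Proposition 5.2).

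\section*{\S2. Preliminaries: formal series and their specializations}

\subsection*{2.1. Conventions}
A \emph{tuple} in the variables $x$ is a finite list of formal series in $x$ without constant term. Limits refer to the $\mm$-adic topology, for which composition is continuous and ideals are closed. If the generic rank of a formal map $\phi$ equals the dimension of its target, then $F\mapsto F\circ\phi$ is injective on formal series \cite[Chapter V]{BER1}.

\subsection*{2.2. Approximation}
We use two known theorems. They apply to infinite families of equations because the rings involved are Noetherian.

\begin{stmt}{Theorem 2.3 (Artin \cite{Ar}, P\l oski \cite{Pl})}
Let $\mathbb K=\R$ or $\C$. Let $a(x)$ be a tuple solving a family of equations $F_i(x,y)=0$, with $F_i\in\mathbb K\{x,y\}$. There are a convergent tuple $A(x,s)$ and a tuple $\sigma(x)$ such that $F_i(x,A(x,s))\equiv0$ for all $i$, and $a(x)=A(x,\sigma(x))$. In particular $a$ is a limit of convergent solutions.
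\end{stmt}

Suppose now that one of the variables $x$, called $u$, is distinguished. Let $\W_x$ be the ring of all series $F(x,c(u))$, where $F$ is convergent and $c$ is a tuple, of any length, in the single variable $u$. These rings form a Weierstrass system over $\C[[u]]$ in the sense of Denef and Lipshitz, whose approximation theorem gives the following.

\begin{stmt}{Theorem 2.4 (Denef--Lipshitz \cite[\S\S1 and 5]{DL}; see also \cite{Ro})}
The rings $\W_x$ are Noetherian. Every tuple $a(x)$ solving a family of equations $F_i(x,y)=0$, with $F_i\in\W_{x,y}$, is a limit of solutions whose components belong to $\W_x$.
\end{stmt}

Theorem 2.4 is not needed for minimal sources.

\subsection*{2.5. Specializations}
Let $\A_x$ denote either $\C\{x\}$ or $\W_x$. In both cases these rings are stable under the following operations on variables other than $u$: differentiating, taking Taylor coefficients, and substituting tuples with components in $\A$.

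A tuple $\tilde a(x)$ is an \emph{$\A$-specialization} of a tuple $a(x)$ of the same length if
\[
F\in\A_{x,y},\quad F(x,a(x))=0\qquad\Longrightarrow\qquad F(x,\tilde a(x))=0 .
\]
A \emph{specialization}, without prefix, refers to $\A_x=\C\{x\}$. We record three properties.
\begin{itemize}
\item[(S1)] The tuple $a$ is a limit of $\A$-specializations with components in $\A_x$. This follows from Theorem 2.3 or 2.4.
\item[(S2)] If $F\in\A_{x,s,y}$ and $F(x,s,a(x))=0$, then $F(x,s,\tilde a(x))=0$ for every $\A$-specialization $\tilde a$. To see this, expand in the extra variables $s$.
\item[(S3)] If the components of $a$ lie in $\A_x$, then $a$ is its only $\A$-specialization.
\end{itemize}

\begin{stmt}{Lemma 2.6}
Let $a(x)$ and $b(x)$ be tuples, and let $F\in\A_{x,y,y'}$. Suppose that $b$ is a limit of tuples $b^\nu$, with components in $\A_x$, such that $F(x,a,b^\nu)=0$. Then $F(x,\tilde a,b)=0$ for every $\A$-specialization $\tilde a$ of $a$.
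\end{stmt}

\begin{proof}
The series $F(x,y,b^\nu(x))$ belongs to $\A_{x,y}$ and vanishes for $y=a$. Hence it vanishes for $y=\tilde a$. Let $\nu$ tend to infinity.
\end{proof}

\section*{\S3. Local geometry of the pair of foliations}

\subsection*{3.1. Flows and orbits}
We refer to \cite[\S3]{Me2} and \cite{BER1} for the facts in this paragraph. The projections $t,\tau\colon\M\to\C^n$ are submersions with fibres of dimension $m$. There are commuting vector fields $\LL_1,\dots,\LL_m$ on $\M$ spanning $\ker d\tau$, and commuting vector fields $\LB_1,\dots,\LB_m$ spanning $\ker dt$. Let $\mathfrak g$ be the Lie algebra generated by both families.

By Nagano's theorem \cite{Na}, $\mathfrak g$ has an integral manifold $\OO$ through $0$. It is the complexification of $O$, and it is a union of fibres of each projection. Thus $\OO$ is defined in $\M$ by $t\in W$, and also by $\tau\in\overline W$.

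If $\mathfrak g$ has constant rank, Frobenius' theorem gives $\delta$ independent real first integrals on $M$. These are CR functions, so they extend to holomorphic functions on $\C^n$ with independent differentials. In particular, if $M$ is irregular, then $\mathfrak g$ spans $T\M$ at a generic point.

\subsection*{3.2. Closed chains}
More generally, let $X=(X_1,\dots,X_m)$ and $Y=(Y_1,\dots,Y_m)$ be two families of holomorphic vector fields on a complex manifold germ $(\mathcal N,0)$, each family being commutative. For $z=(z_1,\dots,z_j)\in(\C^m)^j$, let $\mathcal F_z$ be the flow of $X$ with multitime $z_1$, followed by the flow of $Y$ with multitime $z_2$, then by the flow of $X$ with multitime $z_3$, and so on. Then $\mathcal F_z$ is the identity when $z$ lies in the linear space
\[
V_j=\{(v_1,\dots,v_j,0,-v_j,\dots,-v_1)\}\subset(\C^m)^{2j+1}.
\]
The next lemma is a form of the usual minimality criterion (compare \cite[Th\'eor\`eme 3.21]{Me2}). We include its proof because we shall apply it outside $\M$.

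\begin{stmt}{Lemma 3.3}
If the Lie algebra generated by $X$ and $Y$ spans $T_0\mathcal N$, then for some $j$ the map $(\C^m)^{2j+1}\ni z\mapsto\mathcal F_z(0)$ is a submersion at points of $V_j$ arbitrarily close to $0$.
\end{stmt}

\begin{proof}
Put $G_j(z)=\mathcal F_z(0)$ for $z\in(\C^m)^j$, and let $r_j$ be the generic rank of $G_j$. The sequence $r_j$ is nondecreasing and bounded, so $r_j=r_{j+2}$ for some $j$. Let $v$ be a point close to $0$ at which $G_j$ has rank $r_j$. Then $G_j$ maps a neighbourhood of $v$ onto a submanifold $\Sigma$ of dimension $r_j$.

For $z$ near $v$, the image of $dG_{j+2}(z,0,0)$ contains the tangent space to $\Sigma$ and the values of $X$ and $Y$ at $G_j(z)$. Its dimension is at most $r_j$. Hence $X$, $Y$ and all their brackets are tangent to $\Sigma$, and $r_j=\dim\mathcal N$. Finally,
\[
G_{2j+1}(z,0,-v_j,\dots,-v_1)=\mathcal F_v^{-1}(G_j(z)),
\]
and the right-hand side is a submersion at $z=v$.
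\end{proof}

\subsection*{3.4. Segre chains issued from a transversal}
Assume that $\delta\le1$. If $\delta=1$, choose an equation $w$ of $W$ as the last coordinate $t_n$, and put $\omega=\tau_n$. If $M$ is flat we take $w$ real on $M$, so that $\omega=w$ on $\M$. In general, $w$ and $\omega$ are both reduced equations of $\OO$ in $\M$. Hence
\[
\omega=\Lambda w\quad\text{on }\M, \tag{3.5}
\]
where $\Lambda$ is a unit, and $|\Lambda|=1$ on $M$. After multiplying $w$ by a constant we have $\Lambda(0)=1$. Note that $\operatorname{Im}w|_M$ vanishes to second order along $O$ if and only if $\Lambda=1$ on $O$.

If $\delta=1$, let $\gamma(u)$ be a holomorphic curve in $\M$ with $\gamma(0)=0$ and $w\circ\gamma=u$. If $\delta=0$, the variable $u$ is absent and $\gamma=0$. Take $X=\LL$ and $Y=\LB$, and define
\[
x_k=(u,z_1,\dots,z_k),\qquad \Gamma_k(x_k)=\mathcal F_{(z_1,\dots,z_k)}(\gamma(u))\qquad(k\ge0).
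\]
Let $p_k$ be the component of $\Gamma_k$ that moves at the last step: $p_k=t\circ\Gamma_k$ for $k$ odd, and $p_k=\tau\circ\Gamma_k$ for $k$ even. Put also $p_{-1}=t\circ\Gamma_0$ and $x_{-1}=x_0$. The other component of $\Gamma_k$ is then $p_{k-1}$, so
\[
p_{k+1}(x_k,0)=p_{k-1}(x_{k-1})\qquad(k\ge0). \tag{3.6}
\]
If $\delta=1$, the flows preserve $\OO$. Hence there is a unit $\lambda(x_k)$, with $\lambda(0)=1$, such that
\[
u=\lambda\cdot(w\circ\Gamma_k). \tag{3.7}
\]
In the flat case $\lambda\equiv1$.

\subsection*{3.8. Summary}
Besides (3.6) and (3.7), we shall need only the following fact.

\begin{stmt}{Lemma 3.9}
Let $M$ be minimal, $1$-nonminimal or flat. There are an odd integer $k$ and a linear subspace $V$ of the space of the variables $x_k$, on which $u$ and $\Gamma_k$ vanish, such that $\Gamma_k$ is a submersion into $\M$ at points $v^*\in V$ arbitrarily close to $0$. If $M$ is $1$-nonminimal, then $\lambda=1$ on $V$, and the points $v^*$ can be chosen so that $(\Gamma_k,\lambda)$ is a submersion into $\M\times\C$ there.
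\end{stmt}

\begin{proof}
We take $k=2j+1$ and $V=\{u=0\}\times V_j$, for a suitable $j$. For $v\in V_j$ we have $\Gamma_k(u,v)=\gamma(u)$. So, when $\delta=1$, we have $\lambda=1$ on $V$, and $\partial_u\Gamma_k$ is transversal to $\OO$ along $V$. In the minimal and flat cases it suffices to apply Lemma 3.3 to $\mathcal N=\OO$.

Let $M$ be $1$-nonminimal. Lift each field $Z$ among the $\LL_i$ and $\LB_i$ to $\M\times\C_\ell$ by
\[
\widetilde Z=Z+\frac{Zw}{w}\,\frac{\partial}{\partial\ell}.
\]
The lifts are holomorphic and tangent to $\mathcal N=\OO\times\C$, and lifting respects brackets. Since $we^{-\ell}$ is a first integral of the lifts, the lifted chain issued from $(\gamma(u),0)$ is $(\Gamma_k,-\log\lambda)$. By Lemma 3.3, it is enough to show that the lifts generate a Lie algebra which spans $T_0\mathcal N$.

Suppose that they do not. Their integral manifold through $0$ is then a graph $\ell=\phi$ over $\OO$, and $Z\phi=Zw/w$ on $\OO$. As $\LB_iw=0$ and $\LL_i\omega=0$, equation (3.5) gives
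\[
\LB_i\phi=0,\qquad \LL_i(\phi+\log\Lambda)=0\qquad\text{on }\OO .
\]
Hence $\phi=F_1(t)$ and $\phi+\log\Lambda=\bar F_2(\tau)$ on $\OO$, for some $F_1,F_2\in\C\{t\}$. On $O$, the function $\log\Lambda=\overline{F_2}-F_1$ is purely imaginary. It therefore equals $\overline F-F$, where $F=(F_1+F_2)/2$. For the equation $we^{-F}$ of $W$, the unit in (3.5) becomes $\Lambda e^{F-\overline F}$, which is $1$ on $O$. This contradicts $1$-nonminimality.
\end{proof}

\section*{\S4. Separation of variables along Segre chains}

\subsection*{4.1. Preliminary}
The positive results of the Introduction all come from the following statement, in which the target plays no role.

\begin{stmt}{Theorem 4.2}
Let $a(t)$ and $b(\tau)$ be tuples, and let $R\in\C\{t,\tau,y,y'\}$ satisfy $R(t,\tau,a(t),b(\tau))=0$ on $\M$. If $M$ is minimal or $1$-nonminimal, then
\[
R(t,\tau,\tilde a(t),\tilde b(\tau))=0\quad\text{on }\M
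\]
for all specializations $\tilde a$ of $a$ and $\tilde b$ of $b$. If $M$ is flat, the same holds for all $\W$-specializations, the distinguished variables being $w$ and $\omega$.
\end{stmt}

On the spaces of the variables $x_k$, we take $\A$ to be the family of convergent series if $\delta=0$. If $\delta=1$ we take $\A=\W$, with distinguished variable $u$.

\subsection*{4.3. Induction on the length of the chains}
The next proposition is stated for all tuples at once, so that it can be applied to their derivatives.

\begin{stmt}{Proposition 4.4}
Let $k\ge0$, let $a$ and $b$ be tuples in $n$ variables, and let $F\in\A_{x_k,y,y'}$ satisfy
\[
F(x_k,\,a\circ p_{k-1},\,b\circ p_k)=0 .
\]
Then $F(x_k,\hat a,b\circ p_k)=0$ for every $\A$-specialization $\hat a(x_{k-1})$ of $a\circ p_{k-1}$.
\end{stmt}

\begin{proof}
For $k=0$, the tuple $a\circ p_{-1}$ is zero or depends on $u$ alone, and (S3) applies.

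Assume the proposition for $k$, and let $F(x_{k+1},a\circ p_k,b\circ p_{k+1})=0$. For a multiindex $\alpha$, let $b_\alpha$ be the tuple formed by the derivatives of $b$ of order at most $|\alpha|$, with their constant terms removed. By the chain rule and (3.6), there are series $F_\alpha$ in $\A$ such that
\[
F(x_k,z_{k+1},y,b\circ p_{k+1})=\sum_{\alpha}z_{k+1}^\alpha\,F_\alpha(x_k,y,b_\alpha\circ p_{k-1}). \tag{4.5}
\]
Since $a\circ p_k$ does not depend on $z_{k+1}$, we get, for every $\alpha$,
\[
F_\alpha(x_k,\,a\circ p_k,\,b_\alpha\circ p_{k-1})=0 .
\]
This is a relation of level $k$, in which the \emph{second} tuple lives on the shorter chain. By the induction hypothesis, applied to the pair $(b_\alpha,a)$, it remains true when $b_\alpha\circ p_{k-1}$ is replaced by any of its $\A$-specializations. By (S1), these include tuples with components in $\A_{x_{k-1}}$ which tend to $b_\alpha\circ p_{k-1}$. Lemma 2.6 now gives
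\[
F_\alpha(x_k,\,\hat a,\,b_\alpha\circ p_{k-1})=0
\]
for every $\A$-specialization $\hat a(x_k)$ of $a\circ p_k$. This holds for all $\alpha$, so (4.5) yields $F(x_{k+1},\hat a,b\circ p_{k+1})=0$.
\end{proof}

\subsection*{4.6. Return to the origin}
Fix $k$ and $V$ as in Lemma 3.9. Write $x=x_k$ and $p=p_k=t\circ\Gamma_k$.

\begin{stmt}{Lemma 4.7}
Let $a$ and $\tilde a$ be as in Theorem 4.2. Then $\tilde a\circ p$ is an $\A$-specialization of $a\circ p$.
\end{stmt}

\begin{proof}[Proof for $M$ minimal or flat]
Let $F$ be convergent and let $c(u)$ be a tuple, which is absent if $\delta=0$. For a tuple $\phi(t)$, put
\[
E_\phi=F\big(x,c(u),\phi(p(x))\big).
\]
We must show that $E_a=0$ implies $E_{\tilde a}=0$.

Choose linear coordinates $x=(v,x')$ with $V=\{x'=0\}$. Choose a polydisc $\Delta\subset V$, centred at $0$, along which $F$ and $p$ are holomorphic. Both $u$ and $p$ vanish on $V$. Hence, for every $\phi$, the series $E_\phi$ is a power series in $x'$ whose coefficients are holomorphic on the whole of $\Delta$. By the identity theorem, $E_\phi=0$ if and only if the expansion of $E_\phi$ at some point of $\Delta$ vanishes. We use a point $v^*\in\Delta$ given by Lemma 3.9.

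As $p$ is a submersion at $v^*$, there are holomorphic coordinates $(t,s)$ centred at $v^*$ in which $p=t$. In the flat case, $u=w$ by (3.7). The expansion of $E_\phi$ at $v^*$ is therefore $F^*(t,s,c(w),\phi(t))$, where $F^*$ is convergent and independent of $\phi$. It vanishes for $\phi=a$, and so for $\phi=\tilde a$ by (S2).
\end{proof}

The $1$-nonminimal case of the lemma is proved in \S5.9.

\subsection*{4.8. Proof of Theorem 4.2}
Since $k$ is odd, $\Gamma_{k+1}=(p_k,p_{k+1})$. We have $R(\Gamma_{k+1},a\circ p_k,b\circ p_{k+1})=0$. Proposition 4.4 and Lemma 4.7 give
\[
R(\Gamma_{k+1},\tilde a\circ p_k,b\circ p_{k+1})=0 .
\]
Set $z_{k+1}=0$. The generic rank of $\Gamma_k$ is $\dim\M$, so $R(t,\tau,\tilde a(t),b(\tau))=0$ on $\M$.

This is again a convergent relation between two tuples. The involution $(t,\tau)\mapsto(\bar\tau,\bar t)$ preserves $\M$ and exchanges the roles of the two tuples, and conjugation respects specializations. So the same argument allows us to replace $b$ by $\tilde b$. \qed

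\section*{\S5. Separation of variables for $1$-nonminimal sources}

\subsection*{5.1. Preliminary}
In the $1$-nonminimal case the series $c(u)$ above becomes $c(\lambda w)$, where $\lambda$ is an independent variable. We must therefore study relations between series in $w$ and series in $\lambda w$.

Until \S5.9, tuples depend on one variable $w$. We write $\theta=w\,d/dw$, and $b^{[L]}$ denotes the Taylor polynomial of $b$ of degree $L$. The letter $R$ denotes a function $R(w,\lambda,y,y')$ holomorphic near $(0,\lambda_0,0,0)$, with $\lambda_0\neq0$. Identities involving $\lambda$ are identities between power series whose coefficients are holomorphic in $\lambda$ on a disc. They are unaffected if $\lambda_0$ is moved within that disc.

\begin{stmt}{Proposition 5.2}
If $R(w,\lambda,a(\lambda w),b(w))=0$, then $R(w,\lambda,\tilde a(\lambda w),b(w))=0$ for every specialization $\tilde a$ of $a$.
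\end{stmt}

\subsection*{5.3. Free tuples}
We say that a tuple $\kappa$ \emph{generates} $b$ if $b=B(w,\kappa(w))$ with $B$ convergent. This relation is transitive. A tuple is \emph{free} if no shorter tuple generates it; the empty tuple is free. Every tuple is generated by a free one, namely by a generating tuple of minimal length. A subtuple of a free tuple is free. A tuple which generates a free tuple of the same length is also free.

The rescalings used below are those of N\'eron's desingularization.

\begin{stmt}{Lemma 5.4}
Let $b=(b_1,\dots,b_q)$. Suppose that $R(w,\lambda,a(\lambda w),b(w))=0$, but $R(w,\lambda,a(\lambda w),y')\not\equiv0$. After renumbering the $b_i$ and moving $\lambda_0$, there are integers $K,L$ and a holomorphic germ $\Phi$ such that the tuples $a^*=w^{-K}(a-a^{[K]})$ and $b^*=w^{-L}(b-b^{[L]})$ satisfy
\[
b_1^*(w)=\Phi\big(w,\lambda,a^*(\lambda w),b_2^*(w),\dots,b_q^*(w)\big).
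\]
\end{stmt}

\begin{proof}
Put $P(w,\lambda,y')=R(w,\lambda,a(\lambda w),y')$. Its Taylor expansion at $y'=b(w)$ is nonzero. Replacing $R$ by a suitable derivative in $y'$, we may assume that $P(w,\lambda,b)=0$ and that not all the series $P_{y_i'}(w,\lambda,b)$ vanish. Let $\nu$ be the least of their orders in $w$. We may assume that it is attained for $i=1$, and that the coefficient of $w^\nu$ in $P_{y_1'}(w,\lambda,b)$ does not vanish at $\lambda_0$.

Take $L=\nu+1$ and $K=L+\nu$, and put
\[
G=w^{-K}R\big(w,\lambda,\ a^{[K]}(\lambda w)+(\lambda w)^Ky,\ b^{[L]}(w)+w^Ly'\big).
\]
Modulo $w^K$, the numerator equals $P(w,\lambda,b+w^L(y'-b^*))$. By Taylor's formula this is divisible by $w^{L+\nu}=w^K$. Hence $G$ is holomorphic. It vanishes for $y=a^*(\lambda w)$ and $y'=b^*(w)$, and there
\[
G_{y_1'}=w^{-\nu}P_{y_1'}(w,\lambda,b).
\]
Thus $G=0$ and $G_{y_1'}\ne0$ at $(0,\lambda_0,0,0)$. The implicit function theorem gives $\Phi$.
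\end{proof}

If $b$ is free, so is $b^*$. Taking $a$ empty in the lemma, we conclude that \emph{a free tuple satisfies no nonzero convergent equation $F(w,y)=0$.}

\subsection*{5.5. A convergence criterion}
We use the classical theorem of Briot and Bouquet: a tuple $\beta$ solving a system $\theta\beta=G(w,\beta)$, with $G$ holomorphic at $(0,0)$, converges. It follows from the method of majorants, since the matrices $(jI-G_\beta(0,0))^{-1}$ are bounded for large $j$.

\begin{stmt}{Lemma 5.6}
Let $b\in\C[[w]]$. Suppose that there are one tuple $\kappa$ and convergent series $F_j$ such that $\theta^jb=F_j(w,\kappa(w))$ for all $j\ge0$. Then $b$ converges.
\end{stmt}

\begin{proof}
We may assume that $\kappa$ is free. Consider the infinite matrix whose rows are $A_j=\partial_yF_j(w,\kappa(w))$, and let $r$ be its rank. Since $\kappa$ satisfies no nonzero convergent equation, all minors of order $r+1$ of the matrix $(\partial_yF_j(w,y))_j$ vanish identically. If $r=0$, then $F_0$ does not depend on $y$, and $b$ converges.

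Let $r\ge1$. Choose an $r\times r$ submatrix $Q$ of $(A_j)$ whose determinant has the least possible order $\nu$ in $w$. Let $J$ be the set of its rows, and suppose that it occupies the first $r$ columns. Split $A_j=(A_j',A_j'')$ accordingly. By Cramer's rule and the choice of $Q$, the rows $A_j'Q^{-1}$ have no pole. Put $Q_0=Q^{[\nu]}$. Since $w^\nu Q^{-1}$ has no pole, $Q_0Q^{-1}=I+O(w)$.

Let $T$ be the block diagonal matrix with blocks $Q_0^{-1}$ and $I$. Then $T^{-1}$ is polynomial, $w^\nu T$ is holomorphic, and the rows $A_jT$ have no pole. For $j\in J$, the first $r$ entries of these rows form the matrix $I+O(w)$. Take $L=2\nu+1$, and define
\[
\kappa^*=w^{-L}T^{-1}(\kappa-\kappa^{[L]}),\qquad \beta_j=w^{-L}\theta^j(b-b^{[L]}),
\]
\[
G_j(w,\eta)=w^{-L}\big[F_j(w,\kappa^{[L]}+w^LT\eta)-\theta^jb^{[L]}\big].
\]
The series $\kappa^*$ and $\beta_j$ have no constant term. Since $2(L-\nu)=L+1$, Taylor's formula at $\eta=\kappa^*$ gives
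\[
G_j(w,\eta)=\beta_j+A_jT(\eta-\kappa^*)+O(w).
\]
Hence $G_j$ is holomorphic and vanishes at $0$. Moreover $G_j(w,\kappa^*)=\beta_j$.

The matrix $(\partial_\eta G_j)_j$ has rank at most $r$ everywhere, and its rows indexed by $J$ have rank $r$ at the origin. By the rank theorem, $G_j=\Phi_j(w,(G_i)_{i\in J})$ for every $j$, with $\Phi_j$ convergent. Thus $\beta_j=\Phi_j(w,\beta_J)$, where $\beta_J=(\beta_i)_{i\in J}$. It follows that
\[
\theta\beta_j=\beta_{j+1}-L\beta_j=\Phi_{j+1}(w,\beta_J)-L\beta_j\qquad(j\in J).
\]
By the theorem of Briot and Bouquet, $\beta_J$ converges. So do $\beta_0=\Phi_0(w,\beta_J)$ and $b$.
\end{proof}

\subsection*{5.7. Relations with a free tuple}
We can now show that a free tuple behaves like a list of independent variables, even in the presence of series in $\lambda w$.

\begin{stmt}{Lemma 5.8}
If $b$ is free and $R(w,\lambda,a(\lambda w),b(w))=0$, then $R(w,\lambda,a(\lambda w),y')\equiv0$.
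\end{stmt}

\begin{proof}
We use induction on the length $q$ of $b$, for all $a$ and $R$ at once. The case $q=0$ is trivial. Suppose that the conclusion fails for some $q\ge1$, and apply Lemma 5.4. The tuples $b^*$ and $b''=(b_2^*,\dots,b_q^*)$ are free. Put
\[
\Psi=\Phi(w,\lambda,a^*(\lambda w),y'').
\]
For $y''=b''(w)$ this equals $b_1^*(w)$, so $\partial_\lambda\Psi$ vanishes for $y''=b''(w)$. Now $\partial_\lambda\Psi$ is a holomorphic function of $w$, $\lambda$, $a^*(\lambda w)$, $(\theta a^*)(\lambda w)$ and $y''$. By the induction hypothesis it vanishes identically. Thus $\Psi=\Psi(w,y'')$ does not depend on $\lambda$.

Expanding in powers of $y''$, we get $\Psi_\alpha(w)=\Phi_\alpha(w,\lambda,a^*(\lambda w))$ for each multiindex $\alpha$. Put $c(w)=a^*(\lambda_0w)$, and replace $(w,\lambda)$ by $(e^sw,\lambda_0e^{-s})$:
\[
\Psi_\alpha(e^sw)=\Phi_\alpha\big(e^sw,\lambda_0e^{-s},c(w)\big).
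\]
Differentiating $j$ times at $s=0$, we see that $\theta^j\Psi_\alpha$ is a convergent function of $(w,c(w))$. By Lemma 5.6, every $\Psi_\alpha$ converges.

To pass from the $\Psi_\alpha$ to $\Psi$, we use a device from \cite{Mi1} and \cite[Lemme 7.7]{Me2}. The convergent equations $\Phi_\alpha(w,\lambda_0,y)=\Psi_\alpha(w)$, for all $\alpha$, have the formal solution $c$. By Theorem 2.3 they have a convergent solution $\tilde c$, with $\tilde c(0)=0$. Hence $\Psi=\Phi(w,\lambda_0,\tilde c(w),y'')$ converges. But then $b_1^*=\Psi(w,b'')$ shows that $b''$ generates $b^*$, which contradicts freeness.
\end{proof}

\begin{proof}[Proof of Proposition 5.2]
Write $b=B(w,\kappa(w))$ with $\kappa$ free. By Lemma 5.8,
\[
R(w,\lambda,a(\lambda w),B(w,\eta))\equiv0 .
\]
In the variable $u=\lambda w$, this is a convergent equation for $a(u)$, with the extra variables $\lambda-\lambda_0$ and $\eta$. By (S2) it holds with $\tilde a$ in place of $a$. Substitute $\eta=\kappa(w)$.
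\end{proof}

\subsection*{5.9. End of the proof of Lemma 4.7}
Let $M$ be $1$-nonminimal, and keep the notation $E_\phi$ and $v^*$ of \S4.6. By Lemma 3.9, $(p,\lambda)$ is a submersion at $v^*$. So there are coordinates $(t,\lambda,s)$ near $v^*=(0,1,0)$ in which $p=t$. By (3.7), $u=\lambda w$. The expansion of $E_\phi$ at $v^*$ is
\[
F^*\big(t,\lambda,s,c(\lambda w),\phi(t)\big),
\]
where $F^*$ is holomorphic and independent of $\phi$. Suppose that it vanishes for $\phi=a$.

Each Taylor coefficient of $F^*(t,\lambda,s,y,a(t))$ with respect to $(t_1,\dots,t_{n-1},s)$ has the form $R(w,\lambda,y,b(w))$. Here $b$ consists of finitely many Taylor coefficients of $a$ with respect to $t_1,\dots,t_{n-1}$, with their constant terms removed. Proposition 5.2, applied to each of these, gives
\[
F^*\big(t,\lambda,s,\tilde c(\lambda w),a(t)\big)=0
\]
for every specialization $\tilde c$ of $c$. When $\tilde c$ converges, this is a convergent equation for $a$, so it holds for $\tilde a$ by (S2). By (S1) we may let $\tilde c$ tend to $c$, and we obtain $E_{\tilde a}=0$. This completes the proofs of Lemma 4.7 and Theorem 4.2. \qed

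\section*{\S6. Existence of holomorphic maps and convergence of the reflection mapping}

\subsection*{6.1. Proof of Theorem 1.7}
Apply Theorem 2.3 to the family of all convergent equations satisfied by $h$. We obtain a convergent solution $H(t,s)$ of these equations, with $s\in\C^r$, and a tuple $\sigma$ such that $h=H(t,\sigma(t))$. Let $\sigma_0$ be the Taylor polynomial of $\sigma$ of degree $N$. Replacing $H$ by $H(t,\sigma_0(t)+s)$ and $\sigma$ by $\sigma-\sigma_0$, we may assume that $\sigma$ vanishes to order at least $N$.

For all constants $c,c'\in\C^r$, the tuples $H(t,t_1c)$ and $\bar H(\tau,\tau_1c')$ are specializations of $h$ and $\bar h$. By (1.2) and Theorem 4.2,
\[
\rho'\big(H(t,t_1c),\bar H(\tau,\tau_1c')\big)=0\quad\text{on }\M .
\]
Expand in powers of $c$ and $c'$. Since $t_1\tau_1\not\equiv0$ on $\M$, we get
\[
\rho'\big(H(t,s),\bar H(\tau,s')\big)=0\quad\text{on }\M\times\C^r\times\C^r. \tag{6.2}
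\]
Setting $\tau=\bar t$ and $s'=\bar s$ shows that $H(M\times\C^r)\subset M'$. The holomorphic map $H(t,0)$ sends $M$ into $M'$ and agrees with $h$ modulo $\mm^N$. \qed

\subsection*{6.3. Proof of Theorem 1.9}
Use (6.2) with $\rho'=\xi'-\Theta'(\zeta',t')$, and substitute $s'=\bar\sigma(\tau)$. This gives
\[
\bar g(\tau)=\Theta'\big(\bar f(\tau),H(t,s)\big)\quad\text{on }\M\times\C^r .
\]
The left-hand side does not depend on $s$. So, in the expansion
\[
\Theta'(\zeta',H(t,s))=\sum_\alpha s^\alpha D_\alpha(t,\zeta'),
\]
the components of $D_\alpha$ belong to $\mathcal I_h$ for all $\alpha\ne0$. Substitute $s=\sigma(t)$. Since ideals are closed, $\mathcal R_h'$ is congruent to the convergent map $\xi'-D_0(t,\zeta')$ modulo $\mathcal I_h\cdot\C[[t,\tau']]$.

It remains to check that $\mathcal I_h=0$ in cases (i) and (ii). Take coordinates $(t,\zeta)\in\C^n\times\C^m$ on $\M$, and write $\tau=\tau(t,\zeta)$.

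(i) Let $F=\sum t^\alpha F_\alpha(\zeta')$ be a nonzero element of $\mathcal I_h$. Choose $\alpha$ of minimal length with $F_\alpha\ne0$. The coefficient of $t^\alpha$ in $F(t,\bar f(\tau(t,\zeta)))$ is $F_\alpha(\bar f(\tau(0,\zeta)))$. Hence $\bar F_\alpha\circ f$ vanishes on $S_0$, and $h$ is not CR-transversal.

(ii) The vectors $\partial\tau/\partial\zeta_j$ span a subspace of codimension $d$. So the matrix $\partial_\zeta[\bar h(\tau(t,\zeta))]$ has generic rank at least $(m'+d)-d=m'$. The identity $\bar g=\Theta'(\bar f,h(t))$ shows that the rows coming from $\bar g$ are combinations of those coming from $\bar f$. Thus $(t,\zeta)\mapsto(t,\bar f(\tau(t,\zeta)))$ has generic rank $n+m'$, and $\mathcal I_h=0$. \qed

\subsection*{6.4. Flat sources have the approximation property}
Let $M$ be flat, and fix $N$. By (S1), $h$ has a $\W$-specialization $H(t,c(w))$, with $H$ convergent, which agrees with $h$ modulo $\mm^N$. Its conjugate is a $\W$-specialization of $\bar h$. By Theorem 4.2,
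\[
\rho'\big(H(t,c(w)),\bar H(\tau,\bar c(\omega))\big)=0\quad\text{on }\M .
\]
Choose real-analytic coordinates $(u,s)$ on $M$ with $u=w|_M$. Write $c=c_1+ic_2$, where $c_1$ and $c_2$ have real coefficients. The identity becomes $G(u,s,c_1(u),c_2(u))=0$, with $G$ real-analytic. Expand it in powers of $s$, and apply Theorem 2.3 over $\R$ to the resulting equations in the variable $u$. We obtain convergent real solutions $\tilde c_1,\tilde c_2$ which agree with $c_1,c_2$ modulo $u^N$. The holomorphic map $H(t,\tilde c_1(w)+i\tilde c_2(w))$ sends $M$ into $M'$ and agrees with $h$ modulo $\mm^N$. \qed

\subsection*{6.5. Proof of Corollary 1.13}
Take $H$ and $\sigma$ as in Theorem 1.7, with $N=2$. If $H$ does not depend on $s$, then $h$ converges.

(1) If $h$ diverges, then $H$ depends on $s$. Since $M$ is generic, $H(t,\cdot)$ is nonconstant for $t$ in a dense subset of $M$. For such $t$, every point $H(t,s)$ lies in $\mathcal E'$. So a real-analytic germ $\rho'$ vanishing on $\mathcal E'$ satisfies (6.2). Substituting $s=\sigma(t)$ and $s'=\bar\sigma(\tau)$ gives (1.2). If $\mathcal E'$ is empty, the choice $\rho'=1$ gives a contradiction.

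(2) For small $s$, the map $H(\cdot,s)$ is a local biholomorphism taking $M$ onto a neighbourhood of $0$ in $M'$. Differentiate (6.2) with respect to $s_j$. We find that the holomorphic vector field $(\partial_{s_j}H)(\cdot,s)\circ H(\cdot,s)^{-1}$ is tangent to $M'$. By holomorphic nondegeneracy it vanishes, so $H$ does not depend on $s$.

(3) A holomorphic map from $M$ into $M'$ which agrees with a formal equivalence modulo $\mm^2$ is a biholomorphic equivalence. Such a map exists by Theorem 1.7 or by \S6.4. \qed

\section*{\S7. Formal CR mappings that cannot be approximated}

\subsection*{7.1. Preliminary}
The ``if'' parts of Theorem 1.11 follow from Theorems 1.7 and 1.9 and from \S6.4. For the converse we must treat irregular sources, and sources whose orbits have constant codimension $\delta\ge1$.

Our targets satisfy $M'\subset M\times\C^q$, and our maps are graphs $h=(t,\hat y(t))$. Suppose that a holomorphic map $(\phi,y)\colon M\to M'$ agrees with $h$ modulo $\mm^2$. Then $\phi$ is an automorphism of $M$, and the graph of $y\circ\phi^{-1}$ sends $M$ into $M'$. To disprove the approximation property, it is therefore enough to show that no convergent graph sends $M$ into $M'$.

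\subsection*{7.2. Irregular sources}
As in \cite{KS}, the divergence comes from an irregular singular differential equation. Here Euler's equation serves for every irregular $M$. The divergent series $\hat y(w)=\sum_{j\ge0}j!\,w^{j+1}$ satisfies $w^2\hat y'=\hat y-w$.

Choose the equation $w$ of $W$ so that $\Lambda=1$ on $O$, and hence on $\OO$. Then
\[
\varphi=\frac1\omega-\frac1w
\]
is holomorphic on $\M$, and it is purely imaginary on $M$. Put $\omega_s=\omega/(1-s\omega)$, so that $\partial_s\omega_s=\omega_s^2$ and $\omega_\varphi=w$. Euler's equation gives
\[
\partial_s\big[e^{-s}\hat y(\omega_s)\big]=-e^{-s}\omega_s .
\]
This is an identity between power series in $\omega$ whose coefficients are entire in $s$. Integrating from $0$ to $\varphi$, we obtain
\[
e^{-\varphi/2}\,\hat y(w)-e^{\varphi/2}\,\hat y(\omega)=\psi,\qquad\text{where}\quad
\psi=-\int_0^{\varphi}e^{\varphi/2-s}\,\omega_s\,ds. \tag{7.3}
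\]
The function $\psi$ is holomorphic on $\M$ and vanishes at $0$. By (7.3) it is purely imaginary on $M$. Hence
\[
M'=\{(t,y)\in M\times\C:\ e^{-\varphi/2}y-e^{\varphi/2}\bar y=\psi\}
\]
is a generic submanifold of $\C^{n+1}$ of CR dimension $m$, and $h=(t,\hat y(w))$ sends $M$ into $M'$.

We claim that $\hat y(w)$ is the only formal series whose graph sends $M$ into $M'$. Let $v(t)$ be the difference of two such series. Then $e^{-\varphi}v(t)=\bar v(\tau)$ on $\M$. If $v\ne0$, we have a closed formal meromorphic form on $\M$,
\[
\Omega=\frac{dv}{v}+d\Big(\frac1w\Big)=\frac{d\bar v}{\bar v}+d\Big(\frac1\omega\Big).
\]
The first expression shows that $\Omega$ annihilates the $\LB_i$, and the second that it annihilates the $\LL_i$. Being closed, it annihilates $\mathfrak g$. Since $\mathfrak g$ spans $T\M$ at a generic point, $\Omega=0$. Thus $w^2\partial_wv=v$, which is impossible, as one sees from the terms of lowest order in $w$. This proves the claim, so $M$ does not have the approximation property.

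Take for $z'$ a set of $m$ coordinates over which the Segre varieties of $M$ are graphs. Then $f$ restricts to a coordinate system on $S_0$, so $h$ is CR-transversal. The last component of $\Theta'$ is $e^{-\varphi}y-e^{-\varphi/2}\psi$, where $\varphi$ and $\psi$ are expressed in the coordinates $(\zeta',t)$. Substituting $y=\hat y(w)$ shows that $\mathcal R_h'$ diverges.

\subsection*{7.4. Orbits of constant dimension}
Suppose that the orbits have constant codimension $\delta\ge1$. By \S3.1, we may assume that the coordinates $t_1,\dots,t_\delta$ are real on $M$ and define the orbits. Note that $n>\delta$. The map $h=(t,\hat y(t_1))$, with $\hat y$ as in \S7.2, sends $M$ into $M\times\R$. It is CR-transversal and its reflection mapping diverges. This completes the proof of Theorem 1.11(2).

Now let $\delta\ge2$. We transplant to $M$ Gabrielov's counterexample \cite{Ga} to nested approximation. Put
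\[
\psi=\sum_{j\ge2}\sum_{i>j}\frac{j!}{i!}\,t_1^jt_n^i,\qquad
\hat y_1=\sum_{j\ge2}j!\,t_1^j,\qquad
\hat y_2=-\sum_{j\ge2}\sum_{i\le j}\frac{j!}{i!}\,t_1^{j-i}t_2^i .
\]
The series $\psi$ converges. The series $\psi-e^{t_n}\hat y_1-\hat y_2$ has order at least $2$ and vanishes for $t_2=t_1t_n$. It can therefore be written $(t_2-t_1t_n)\hat y_3$, with $\hat y_3(0)=0$. So the graph of $(\hat y_1,\hat y_2,\hat y_3)$ sends $M$ into the real-analytic set
\[
M'=\{(t,y)\in M\times\R^2\times\C:\ e^{t_n}y_1+y_2+(t_2-t_1t_n)y_3=\psi(t)\}.
\]

Suppose that the graph of a holomorphic map $y(t)$ does the same. The functions $y_1$ and $y_2$ are real on $M$, so they are constant on the orbits and depend only on $t_1,\dots,t_\delta$. Since $M$ is generic, the equation defining $M'$ holds identically in $t$. Set $t_2=t_1t_n$ and $t_3=\dots=t_{n-1}=0$. Then $y_1=\sum P_j(t_n)t_1^j$ and $y_2=\sum Q_j(t_n)t_1^j$, with polynomials $P_j$ and $Q_j$. For $j\ge2$ we get
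\[
e^{t_n}P_j(t_n)+Q_j(t_n)=j!\Big(e^{t_n}-\sum_{i\le j}\frac{t_n^i}{i!}\Big).
\]
The exponential is not a rational function, so $P_j=j!$. Hence $y_1(t_1,0,\dots,0)$ diverges, a contradiction. Thus $M$ does not have the approximation property, and Theorem 1.11 is proved. \qed

\end{document}
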